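# Interior $C^{1,\alpha}$ regularity and the Dirichlet problem for $p$-area minimizers in $\mathbb H^n$, $n\ge2$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every BV minimizer of the $p$-area in the Heisenberg group $\mathbb H^n$, $n\ge2$, is locally $C^{1,\alpha}$, also across its singular set. Consequently the Dirichlet problem on a $C^2$ domain is uniquely solvable for all continuous data if and only if the domain is mean convex. Regularity, existence and uniqueness extend to $\int|Du+F|+Hu$ when $dF$ has rank at least four.

## 1. Introduction

Let $\Omega\subset\mathbb R^m$ be open. We identify vector fields with 1-forms and consider
$$\mathcal F(u;\Omega)=|Du+F|(\Omega)+\int_\Omega Hu\,dx .$$
The *Heisenberg case* is $m=2n$, $F=(-x_2,x_1,\dots,-x_{2n},x_{2n-1})$, $H=0$. Then $\mathcal F$ is the $p$-area of the graph $t=u(x)$ in $\mathbb H^n$.

A *local minimizer* is a function $u\in BV_{loc}(\Omega)$ that minimizes $\mathcal F$ under compactly supported BV perturbations. By strict approximation, the $W^{1,1}$ minimizers of [CHY] are local minimizers.

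### Known results

- Cheng, Hwang and Yang [CHY, Theorems A, B] construct Lipschitz minimizers when $H=0$, $dF$ is constant, $\Omega$ is parabolically convex, and the domain and data are $C^{2,\alpha}$. They prove uniqueness in $W^{1,2}$ under a sign condition on $dF$.
- In $\mathbb H^n$, Lipschitz minimizers also exist under the bounded slope condition, and are then unique in BV [PSTV]. They exist too for constant $H$ and smooth data under a strict boundary curvature condition [GPPV].
- Cheng and Hwang [CH] introduced the rank condition used below and derived uniqueness from it for minimizers with two derivatives. They note that uniqueness in BV is unknown.
- Serra Cassano and Vittone [SV] prove that BV minimizers in the Heisenberg case are locally bounded, and may be discontinuous if $n=1$.
- Pozuelo and Verzellesi [PV] prove an interior gradient estimate for the Riemannian approximation, with a constant depending on the approximation parameter. Their limits lie in $BV_{loc}\cap L^\infty_{loc}$.
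- For $n\ge2$, Capogna, Citti and Manfredini [CCM] prove smoothness of limits of Riemannian minimal intrinsic graphs, *assuming* a uniform Lipschitz bound.

To my knowledge, local boundedness was the best regularity known for general minimizers.

### New results

Put $\omega=dF$, so $\omega_{ij}=\partial_iF_j-\partial_jF_i$. Our hypothesis is
$$\operatorname{rank}\omega\ge4\quad\text{at every point.}\tag{R}$$
Equivalently, $\sigma\mapsto\omega\wedge\sigma$ is injective on 1-forms, that is, $\omega$ vanishes on no hyperplane. This holds in $\mathbb H^n$ exactly when $n\ge2$.

**Theorem 1.** *Let $F\in C^{1,1}_{loc}(\Omega)$ satisfy (R), let $H$ be locally Lipschitz, and let $u$ be a local minimizer. Then for each $\Omega'\Subset\Omega$ there is $\alpha>0$, independent of $u$ and $H$, with $u\in C^{1,\alpha}(\Omega')$. The singular set $\{\nabla u+F=0\}$ is closed in $\Omega$ and has measure zero.*

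*In the Heisenberg case with $n\ge2$, $\alpha$ depends only on $n$, $u$ is $C^\infty$ off the singular set, and for $B_r(x_0)\Subset\Omega$*
$$|\nabla u+F|(x_0)\le r\exp\Big(C_n+C_nr^{-2n-1}\int_{B_r(x_0)}|\nabla u+F|\Big).\tag{1.1}$$

Now let $\Omega$ be a bounded connected Lipschitz domain. Assume that, near $\overline\Omega$, $F$ is $C^{1,1}$ and satisfies (R), and $H$ is Lipschitz. Assume also the usual coercivity condition, which is void if $H=0$: for some $\kappa_0>0$,
$$\Big|\int_\Omega Hw\Big|\le(1-\kappa_0)\Big(|Dw|(\Omega)+\int_{\partial\Omega}|w|\Big)\quad\text{for all }w\in BV(\Omega).\tag{1.2}$$
For $\varphi\in L^1(\partial\Omega)$ put $J(u)=\mathcal F(u;\Omega)+\int_{\partial\Omega}|u-\varphi|$. Let $H_{\partial\Omega}$ be the sum of the principal curvatures, positive for balls.

**Theorem 2.**

(a) *$J$ has a minimizer in $BV(\Omega)$, and any two minimizers differ by a constant.*

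(b) *If $\partial\Omega$ is $C^2$, $H_{\partial\Omega}\ge|H|$ on $\partial\Omega$, and $\varphi$ is continuous, then the minimizer is unique, lies in $C(\overline\Omega)\cap C^1(\Omega)$, and equals $\varphi$ on $\partial\Omega$.*

(c) *If $H=0$, $\partial\Omega$ is $C^2$, and $H_{\partial\Omega}<0$ somewhere, then for some smooth $\varphi$ no minimizer attains $\varphi$ continuously.*

Theorem 1 is false in rank two, by [CHY, Example 7.2] and [SV]. Adding dummy variables gives such examples in every dimension. We prove nothing new in $\mathbb H^1$, and we do not claim Lipschitz bounds up to the boundary.

The key step is a pair of Sobolev and Poincaré inequalities on the approximating graphs, uniform in the approximation parameter. We then adapt the gradient estimate of Bombieri–De Giorgi–Miranda and Trudinger (see [GT, §16.2]), the Harnack inequality of Bombieri–Giusti [BG], and the degenerate/nondegenerate alternative familiar from the $p$-Laplacian.

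## 2. The regularized equation

As in [CHY], for $\varepsilon>0$ and smooth $u,F,H$ we consider
$$\operatorname{div}\nu=H,\qquad \xi=\nabla u+F,\quad W=\sqrt{\varepsilon^2+|\xi|^2},\quad\nu=\xi/W.\tag{2.1}$$
Fix $K\ge1$. A smooth solution on $\overline B_R$ is *normalized* if $u(0)=0$, $F(0)=0$, and
$$\varepsilon,\ |H|,\ |\nabla H|\le1,\qquad|\nabla F|,\ |\nabla^2F|\le K,\qquad|\omega\wedge\sigma|\ge|\sigma|/K\ \text{ for all 1-forms }\sigma.$$
It is *$\eta$-flat* if in addition $\varepsilon,|H|,|\nabla H|,|\nabla^2F|\le\eta$. The rescaling
$$u_r(x)=\frac{u(x_0+rx)-u(x_0)+rF(x_0)\cdot x}{r^2},\quad F_r(x)=\frac{F(x_0+rx)-F(x_0)}r,\quad H_r(x)=rH(x_0+rx)\tag{2.2}$$
preserves (2.1) and divides $\varepsilon,\xi,W$ by $r$.

Through Lemma 9 all solutions are normalized. Constants $c,C>0$ depend on $m$, $K$ and the radii involved, but **never on $\varepsilon$ or $u$**. Repeated indices are summed. Put
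$$a=I-\nu\otimes\nu,\quad\delta f=a^{1/2}\nabla f,\quad d\mu=W\,dx,\quad\mathcal Lf=W^{-1}\operatorname{div}(Wa\nabla f),$$
$$v=\log W,\qquad A^2=W^{-2}\,a(\partial_k\xi,\partial_k\xi).$$
With $\omega_k=(\omega_{kj})_j$ we have $\partial_k\xi=\nabla\xi_k+\omega_k$. Differentiating (2.1) gives, for $\zeta\in\mathrm{Lip}_c$,
$$\partial_k\nu=W^{-1}a(\nabla\xi_k+\omega_k),\qquad\int\partial_k\nu\cdot\nabla\zeta\,dx=-\int\zeta\,\partial_kH\,dx.\tag{2.3}$$

**Lemma 3.** *We have*
$$\mathcal Lv=A^2+\nu\cdot\nabla H-W^{-1}\nu_k\partial_j\omega_{kj},\qquad|\delta v|\le A+C/W,\qquad|\nabla\nu|\le A.\tag{2.4}$$
*Moreover $W^{-1}\le CA$, and hence $|\delta v|\le CA$ and $\mathcal Lv\ge A^2/2-C$. There is $p_0\in(0,1]$ such that $\mathcal LW^{-p_0}\le CW^{-p_0}$ and*
$$\int f^2A^2W^{-p}d\mu\le C\int(f^2+|\delta f|^2)W^{-p}d\mu\qquad(0\le p\le p_0,\ f\in \mathrm{Lip}_c(B_R)).\tag{2.5}$$

*Proof.* We have $\nabla W=\nu_k\nabla\xi_k$ and $\nu_k\omega_k\perp\nu$. So (2.3) gives $a\nabla W=\xi_k\partial_k\nu-\nu_k\omega_k$. Also
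$$\operatorname{div}(\xi_k\partial_k\nu)=WA^2-\omega_{kj}\partial_k\nu_j+\xi\cdot\nabla H,\qquad\operatorname{div}(\nu_k\omega_k)=-\omega_{kj}\partial_k\nu_j+\nu_k\partial_j\omega_{kj}.$$
Subtracting proves the identity. The two inequalities in (2.4) follow from the formulas for $\nabla W$ and $\partial_k\nu$. So far (R) has not been used.

By the lower bound on $\omega$, there are unit vectors $y,z\perp\nu$ with
$$c\le|\omega(y,z)|=|\partial_y\xi\cdot z-\partial_z\xi\cdot y|\le2WA.$$
Choose $p_0$ with $p_0|\delta v|^2\le A^2/4$. Then $\mathcal LW^{-p_0}=p_0W^{-p_0}(p_0|\delta v|^2-\mathcal Lv)\le CW^{-p_0}$. Testing $\mathcal Lv\ge A^2/2-C$ with $f^2W^{-p}$ gives (2.5). ∎

On $B_R\times\mathbb R$ define
$$T=\partial_t,\qquad X_i=\partial_i-F_iT,\qquad\theta=dt+F,\qquad|\mathbf Xh|=|Xh|+\varepsilon|Th|,$$
$$E^\pm=\{\pm(u-t)>0\},\qquad Q_s=B_s\times(-s^2,s^2).$$
The field $Z=\nu_iX_i-\varepsilon^2W^{-1}T$ satisfies $\operatorname{div}Z=H$, $Z(u-t)=W$ and $|Zh|\le|\mathbf Xh|$. Hence, for $h\in\mathrm{Lip}_c(B_R\times\mathbb R)$,
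$$\int h(x,u(x))\,d\mu=\mp\int_{E^\pm}(Zh+Hh)\le\int_{E^\pm}(|\mathbf Xh|+|h|).\tag{2.6}$$

Let $\rho=\max(|x|,|u|^{1/2})$ and $U_s=\{\rho<s\}\subset B_s$. By (2.6), $\mu(U_s)\le C$ for $s\le R-1$.

Since $a(\xi,\xi)\le\varepsilon^2$, we have $|\delta u|\le\varepsilon+|F|$. So for $\frac14\le s<s'<R$, functions of $\rho$ provide cutoffs $\zeta\in\mathrm{Lip}_c(U_{s'})$ with $\zeta=1$ on $U_s$ and $|\delta\zeta|\le C/(s'-s)$.

Finally, $a\ge\varepsilon^2W^{-2}I$, and $|\delta f|$ dominates the component of $\nabla f$ orthogonal to $\xi$. Therefore
$$\varepsilon|\nabla f|\le W|\delta f|,\qquad|\xi\wedge df|\le W|\delta f|,\qquad|\xi\wedge df\wedge dg|\le W|\delta f||\delta g|.\tag{2.7}$$

## 3. A uniform Sobolev inequality

Fix $q\in(1,\frac{m+2}{m+1})$ and put $Q'_s=B_s\times(-L_s,L_s)$, where $L_s=(1+K)s^2$. For a 1-form $\beta$ on $B_R\times\mathbb R$ write
$$\beta=\beta_H+\lambda\theta,\qquad d\beta=\gamma+\sigma\wedge\theta,$$
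where $\beta_H,\gamma,\sigma$ involve only the $dx_i$. The next lemma is an elementary relative of the Poincaré inequalities of Baldi, Franchi and Pansu for Rumin's complex [BFP].

**Lemma 4.** *For every smooth $\beta$ there is a smooth $g$ on $B_R\times\mathbb R$ such that, for all $1\le s\le R$,*
$$\|\beta_H-Xg\|_q\le C\|\gamma\|_1,\qquad\|\lambda-Tg\|_q\le C\|\sigma\|_1,\qquad\|g\|_q\le C(\|\beta_H\|_1+\|\gamma\|_1).$$
*Here $\|\cdot\|_q$ is taken on $Q_s$, $\|\cdot\|_1$ is taken on $Q'_s$, and $C$ is independent of $R$. Moreover, a family of smooth functions with $\|h\|_1+\|Xh\|_1$ bounded is precompact in $L^1(Q_s)$, even if the normalized $F$ varies.*

*Proof.* Let $d_H=dx_i\wedge X_i$. From $d\theta=\omega$ and $dd\beta=0$ we get
$$\lambda\omega=\gamma-d_H\beta_H,\qquad\sigma\wedge\omega=d_H\gamma.\tag{3.1}$$
Thus $\lambda$ is a linear combination of the $\gamma_{ij}$ and $X_k(\beta_H)_j$. By (R), $\sigma$ is a linear combination of the $X_k\gamma_{ij}$. The coefficients are functions of $x$, bounded in $C^1$.

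Join $p=(x,t)$ to $z=(y,\tau)\in Q_1$ by the curve
$$\Gamma(r)=\big(x_r,\ t+r^2(\tau-t)-(r-r^2)F(x)\cdot(y-x)\big),\qquad x_r=x+r(y-x),\quad 0\le r\le1.$$
It stays in $Q'_s$ if $p\in Q_s$. Put $M_rh(p)=\int_{Q_1}|h(\Gamma(r))|\,dz$.

The map $z\mapsto\Gamma(r)$ is affine with Jacobian $r^{m+2}$. A point $(x',t')$ lies in its image only if $|x'-x|\le Cr$ and $|t'-t+F(x)\cdot(x'-x)|\le Cr^2$. These conditions confine $p$ to a set of measure at most $Cr^{m+2}$. Minkowski's inequality gives
$$\|M_rh\|_{L^1(Q_s)}\le C\|h\|_1,\qquad\|M_rh\|_q\le Cr^{-(m+2)(1-1/q)}\|h\|_1.\tag{3.2}$$
The last power of $r$ is integrable on $(0,1)$.

Put $\hat F=(F(x_r)-F(x))/r$. Differentiating $\Gamma$ in $r$, in $p$ and in $z$, we find
$$\dot\Gamma=(y-x)_kX_k+rb_0T,\qquad X_i^{(p)}\Gamma=(1-r)X_i+rb_iT,\qquad T^{(p)}\Gamma=(1-r^2)T,$$
$$r(X_kh)\circ\Gamma=\big(\partial_{y_k}-(\hat F_k+F_k(x))\partial_\tau\big)(h\circ\Gamma).$$
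Here $b_0=2(\tau-t)+(2F(x)+\hat F)\cdot(y-x)$ and $b_i=(1-r)(\hat F_i-\partial_iF(x)\cdot(y-x))$. These functions and their first $z$-derivatives are bounded. Integration by parts in $z$ gives
$$\Big|\int\psi(z)\,r\,(X_kh)(\Gamma(r))\,dz\Big|\le C\|\psi\|_{C^1}M_rh(p)\qquad(\psi\in C_c^1(Q_1)).\tag{3.3}$$

Fix $\Psi\in C_c^\infty(Q_1)$ with integral 1 and define
$$g(p)=-\int\Psi(z)\int_0^1\beta(\dot\Gamma)\,dr\,dz.$$
By (3.1) and (3.3), $|g|\le C\int_0^1(M_r\beta_H+M_r\gamma)\,dr$. For $Y=X_i$ or $Y=T$, the first variation of a line integral gives
$$\beta(Y)-Yg=\int\Psi(z)\int_0^1d\beta(Y^{(p)}\Gamma,\dot\Gamma)\,dr\,dz.$$
For $Y=T$ the integrand is bounded by $C|\sigma|$. For $Y=X_i$ it is a combination of components of $\gamma$ and $r\sigma$, so (3.1) and (3.3) bound the right side by $C\int_0^1M_r\gamma\,dr$. Now (3.2) gives the three estimates.

For compactness, let $h_\ell(p)=\int\Psi(z)h(\Gamma(\ell))\,dz$. The argument for $|g|$, applied to $\beta=dh$ on $0<r<\ell$, gives $\|h-h_\ell\|_{L^1(Q_s)}\le C\ell\|Xh\|_1$. Changing variables from $z$ to $\Gamma(\ell)$ gives $\|h_\ell\|_{C^1(Q_s)}\le C_\ell\|h\|_1$. Precompactness follows. ∎

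We use the lemma to write a function on the graph as a jump. Let $f$ be smooth on $\overline B_R$, let $\iota>0$, and put $U_s'=B_s\cap\{|u|<L_s+1\}$. Then there are smooth functions $g^\pm$ with $g^+-g^-=f$ such that, for all $1\le s\le R$,
$$\|\mathbf Xg^\pm\|_{L^q(E^\pm\cap Q_s)}\le C\int_{U_s'}|\delta f|\,d\mu+\iota,\qquad\|g^\pm\|_{L^q(E^\pm\cap Q_s)}\le C\int_{U_s'}(|f|+|\delta f|)\,d\mu+\iota.\tag{3.4}$$

Indeed, let $\chi=\chi_0(u-t)$, where $\chi_0$ is smooth and increases from 0 to 1 on $[-\ell,\ell]$. For $\beta=f\,d\chi=f\chi_0'\,(\xi-\theta)$ we have $\gamma=\chi_0'\,df\wedge\xi$ and $\sigma=-\chi_0'\,df$. Take $g$ from Lemma 4 and put $g^+=g+(1-\chi)f$ and $g^-=g-\chi f$. Then
$$dg^+=dg-\beta+(1-\chi)df,\qquad dg^-=dg-\beta-\chi\,df.$$
As $\ell\to0$, $1-\chi\to0$ on $E^+$ and $\chi\to0$ on $E^-$. So (3.4) follows from (2.7) for small $\ell$.

**Proposition 5.** *If $s\le R-1$ and $f\in\mathrm{Lip}_c(U_s)$, then*
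$$\|f\|_{L^q(\mu)}\le C\int(|\delta f|+|f|)\,d\mu,\qquad\|f\|^2_{L^{2q}(\mu)}\le C\int(|\delta f|^2+f^2)\,d\mu.\tag{3.5}$$

*Proof.* We may assume $f$ is smooth. Apply (2.6) on $E^\pm$ to $\zeta|g^\pm|^q$, where $0\le\zeta\in C_c^\infty(Q_{s+1})$ equals 1 on $Q_s$. Hölder's inequality and (3.4) bound the $L^q(U_s,\mu)$ norms of the traces of $g^\pm$. Their difference is $f$, and letting $\iota\to0$ gives the first inequality. Applying it to $f^2$ gives the second. ∎

Applying (3.5) to cutoffs shows that $V(s)=\mu(U_s)>0$ satisfies $V^{1/q}\le C(V'+V)$ a.e. on $(\frac12,1)$. Hence, if $R\ge2$,
$$\mu(U_1)\ge c.\tag{3.6}$$

## 4. Poincaré and Harnack inequalities

We use the following result [BG, Theorem 1]: *the boundary of a set that minimizes perimeter in all of $\mathbb R^m$ is indecomposable.* In particular, such a set $D$ is not a disjoint union of two sets $D_1,D_2$ of positive measure with $|D\chi_D|=|D\chi_{D_1}|+|D\chi_{D_2}|$.

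**Proposition 6.** *There are $\Lambda\ge10$ and $\eta_0>0$, depending only on $m,K$, such that for every $\eta_0$-flat solution on $B_{2\Lambda}$ and every Lipschitz $f$,*
$$\inf_{k\in\mathbb R}\int_{U_3}|f-k|\,d\mu\le C\int_{U_{\Lambda/2}}|\delta f|\,d\mu.$$

*Proof.* We first prove a qualitative version.

**Claim.** *Consider $(1/j)$-flat solutions on $B_{4j}$ and Lipschitz functions $0\le f_j\le1$ with $\int_{U_j}|\delta f_j|\,d\mu_j\to0$. Then $\inf_k\int_{U_4}|f_j-k|\,d\mu_j\to0$.*

*Step 1: a calibrated limit.* It suffices to argue along a subsequence, and we may take $f_j$ smooth. Choose $g_j^\pm$ by (3.4) with $\iota=1/j$. For each $s$, the functions $g_j^+$ are bounded in $L^q(E_j^+\cap Q_s)$, and $\mathbf Xg_j^+$ tends to 0 in that norm.

By (2.6), the functions $\chi_{E_j^+}$ and $g_j^+\chi_{E_j^+}$ have locally bounded $X$-variation, uniformly in $j$. We apply the compactness in Lemma 4, after smoothing $\chi_{E_j^+}$ as above. Along a subsequence they converge in $L^1_{loc}(\mathbb R^{m+1})$ and a.e. to $\chi_E$ and $g_\infty\chi_E$.

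We may also assume that $F_j$ converges in $C^1_{loc}$ to a linear field satisfying (R), and that $\nu_j\rightharpoonup\nu$ weakly$^*$. Then $\nu=\nu(x)$, $|\nu|\le1$ and $\operatorname{div}\nu=0$.

Let $\psi\ge0$ be bounded and smooth with bounded derivative, and put $h_j=\psi(g_j^+)\chi_{E_j^+}$. For $0\le\zeta\in C_c^\infty$, the identity in (2.6) gives
$$\int\zeta|Xh_j|\le\int\zeta\psi(g_j^+)\,d\mu_j+o(1)=-\int h_j\,\nu_j\cdot X\zeta+o(1).$$
So $h=\psi(g_\infty)\chi_E$ satisfies, for the limit fields $X$,
$$\int\zeta|Xh|\le-\int h\,\nu\cdot X\zeta\qquad\text{for all }0\le\zeta\in C_c^\infty(\mathbb R^{m+1}).\tag{4.1}$$
This property is preserved by $L^1_{loc}$ limits and by vertical translations.

*Step 2: $E$ is essentially open.* Since $\int\nu\cdot X\zeta=0$, (4.1) with $\psi=1$ gives $\int\zeta|X\chi_E|\le\int_{E^c}|X\zeta|$.

The limit fields generate a Carnot group of homogeneous dimension $m+2$. Apply its $L^1$ Sobolev inequality [GN] to $\zeta\chi_{E^c}$, with $\zeta$ a function of the Carnot–Carathéodory distance from a point $p$. For the corresponding balls, $V(r)=|B(p,r)\setminus E|$ then satisfies $V^{(m+1)/(m+2)}\le CV'$ a.e.

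Thus either $V(r)=0$ for some $r>0$, or $V(r)\ge cr^{m+2}$ for all $r$. The second case is impossible at a density point of $E$. Hence $E$ agrees a.e. with the open set $E^\circ$ of points having a neighbourhood almost contained in $E$. As $E$ is a limit of subgraphs, downward translations map $E^\circ$ into itself.

*Step 3: $g_\infty$ is constant on $E$.* Otherwise, for some $k$, both $S_1=E\cap\{g_\infty<k\}$ and $S_2=E\setminus S_1$ have positive measure. Their indicators satisfy (4.1).

Adding the two inequalities for $\zeta$ supported in $E^\circ$ shows that $X\chi_{S_i}=0$ in $E^\circ$. Since $[X_k,X_l]=-\omega_{kl}T$, also $T\chi_{S_i}=0$ there. So each $S_i$ is a.e. a union of components of $E^\circ$. Their projections $D_1,D_2\subset\mathbb R^m$ are nonempty, open and disjoint, and the upward translates of $S_i$ increase to $D_i\times\mathbb R$.

These cylinders therefore satisfy (4.1). Product test functions give
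$$\int\zeta|D\chi_{D_i}|\le-\int_{D_i}\nu\cdot\nabla\zeta\qquad(0\le\zeta\in C_c^\infty(\mathbb R^m)).$$
On the other hand, mollifying $\nu$ shows that $-\int_{D'}\nu\cdot\nabla\zeta\le\int\zeta|D\chi_{D'}|$ for every set $D'$ of locally finite perimeter.

Taking $D'=D:=D_1\cup D_2$ gives $|D\chi_D|=|D\chi_{D_1}|+|D\chi_{D_2}|$. Taking for $D'$ a compact perturbation of $D$, with $\zeta=1$ near $D\triangle D'$, shows that $D$ minimizes perimeter. This contradicts [BG, Theorem 1].

Thus $(g_j^+-k^+)\chi_{E_j^+}\to0$ in $L^1_{loc}$ for a constant $k^+$. By (2.6), the traces satisfy $\int_{U_4}|g_j^+-k^+|\,d\mu_j\to0$. Changing the signs of $u,F,H,t$ gives the same for $g_j^-$ with a constant $k^-$. Since $f_j=g_j^+-g_j^-$, the Claim follows.

*Step 4: the inequality.* Let $\tau>0$ be small. By the Claim there is $j\ge5$ such that, for $(1/j)$-flat solutions on $B_{4j}$ and $0\le f\le1$, the bound $\int_{U_j}|\delta f|\,d\mu<1/j$ implies $\inf_k\int_{U_4}|f-k|\,d\mu\le\tau$. Set $\Lambda=2j$ and $\eta_0=1/j$.

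For a general Lipschitz $f$ put
$$P(k)=-\frac d{dk}\int_{U_j\cap\{f>k\}}|\delta f|\,d\mu.$$
Fix $k$ where this derivative exists, and let $S=\{f>k\}$. The functions $f_i=\min(1,i(f-k)_+)$ tend to $\chi_S$, and $\int_{U_j}|\delta f_i|\,d\mu\to P(k)$. We show that
$$\min\{\mu(U_3\cap S),\mu(U_3\setminus S)\}\le CP(k).\tag{4.2}$$

This is clear if $P(k)\ge1/j$. Otherwise, after replacing $S$ by its complement if necessary, $V(s)=\mu(S\cap U_s)$ satisfies $V(4)\le\tau$. Inequality (3.5), applied to $f_i$ (or $1-f_i$) times cutoffs, gives $V^{1/q}\le C(P+V'+V)$ a.e. on $(3,4)$, with $C$ independent of $j$. For small $\tau$ this becomes $V^{1/q}\le C_1(P+V')$.

If $V(3)^{1/q}>2C_1P$, then $V^{1/q}\le2C_1V'$ on $(3,4)$. This forces $V(4)\ge c$, which is impossible for small $\tau$. Hence $V(3)\le V(3)^{1/q}\le2C_1P$, proving (4.2).

Integrating (4.2) in $k$ bounds the $L^1(U_3,\mu)$ distance from $f$ to its median. ∎

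We record two consequences of Moser's iteration. The first uses only cutoffs and the second inequality in (3.5). It therefore holds for any measure satisfying such an inequality with some $q>1$.

**(M)** *Let $\frac14\le s<s'\le R-1$, and let $f>0$ be Lipschitz. Suppose that*
$$\int\zeta^2|\delta f^{p/2}|^2d\mu\le Cp^2\int(\zeta^2+|\delta\zeta|^2)f^pd\mu$$
*for all $p\ge2$ and $\zeta\in\mathrm{Lip}_c(U_{s'})$. Then $\sup_{U_s}f\le C_p\|f\|_{L^p(U_{s'},\mu)}$ for every $p>0$.*

**Proposition 7 (weak Harnack inequality).** *Consider an $\eta_0$-flat solution on $B_{2\Lambda}$. Let $1\le\vartheta\le K_1$ be measurable and let $k\ge0$. Let $f\ge0$ be Lipschitz on $U_\Lambda$, with*
$$\int\vartheta\,\delta f\cdot\delta\zeta\,d\mu\ge-\int\big(k|\delta\zeta|+(k+K_1f)\zeta\big)d\mu\qquad(0\le\zeta\in\mathrm{Lip}_c(U_\Lambda)).$$
*Then $\int_{U_2}f\,d\mu\le C(m,K,K_1)(\inf_{U_1}f+k)$.*

*Proof.* We may assume $k>0$. Put $\bar f=f+k$. Testing with $\zeta^2\bar f^{p-1}$ gives, uniformly in $p\le1/q$,
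$$\int\zeta^2\bar f^{p-2}|\delta f|^2d\mu\le C\int(\zeta^2+|\delta\zeta|^2)\bar f^pd\mu.$$
For $p=0$, Proposition 6 yields $\ell>0$ with $\int_{U_3}|\log(\bar f/\ell)|\,d\mu\le C$. For $p\ne0$, Moser's iteration with (3.5) yields a constant $b$ such that, for $2\le s<s'\le3$ and $0<p\le\frac12$,
$$\|\bar f\|_{L^1(U_s)}\le\Big(\frac C{(s'-s)^{b}}\Big)^{1/p}\|\bar f\|_{L^p(U_{s'})},\qquad\sup_{U_s}\bar f^{-1}\le\Big(\frac C{(s'-s)^{b}}\Big)^{1/p}\|\bar f^{-1}\|_{L^p(U_{s'})}.$$
Since $c\le\mu(U_3)\le C$, these are the hypotheses of the measure-theoretic lemma of Bombieri and Giusti ([BG]; see [S, Lemma 2.2.6]) for $\bar f/\ell$ and $\ell/\bar f$. It gives $\|\bar f\|_{L^1(U_2)}\le C\ell$ and $\ell\le C\inf_{U_2}\bar f$. ∎

## 5. The gradient bound

**Proposition 8.** *A normalized solution on $B_4$ satisfies $\log W(0)\le C(1+\mu(B_3))$.*

*Proof.* Let $f=1+v_+$. Testing $\mathcal Lv\ge-C$ with $\zeta^2(f^{p-1}-1)$ shows that (M) applies to $f$. So it suffices to prove $\int_{U_1}v_+\,d\mu\le C\mu(B_3)$.

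By (R) there are $(m-3)$-forms $\Theta_k$, bounded in $C^1$, with $\omega\wedge\sigma\wedge\Theta_k=\sigma_k\,dx$ for all 1-forms $\sigma$. Since $\omega\wedge dh=d(\xi\wedge dh)$, integration by parts and (2.7) give
$$\Big|\int g\,\partial_kh\,dx\Big|=\Big|\int\xi\wedge dh\wedge d(g\Theta_k)\Big|\le C\int(|g|+|\delta g|)|\delta h|\,d\mu\tag{5.1}$$
for Lipschitz $g,h$ with $g$ compactly supported.

Let $0\le\zeta\in C_c^\infty(B_2)$ equal 1 on $B_1$, and let $\bar u=\max(-1,\min(u,1))$. Test (2.1) with $\zeta\bar uv_+$. Since $\nu\cdot\nabla u\ge W-C$ and $v_+\le W$,
$$\int_{U_1}v_+\,d\mu\le C\mu(B_2)+\Big|\int\zeta\bar u\,\nu_k\,\partial_kv_+\,dx\Big|.$$
Apply (5.1) with $g=\zeta\bar u\nu_k$ and $h=v_+$. By Lemma 3, the last term is at most $C\int_{B_2}(1+A)A\,d\mu$. By (2.5) with $p=0$, this is at most $C\mu(B_3)$. ∎

## 6. Hölder continuity of the gradient

**Lemma 9.** *There are $\eta\in(0,\eta_0]$ and $c_0>0$, depending only on $m,K$, with the following property. Consider an $\eta$-flat solution on $B_{2\Lambda}$ and put $M=\sup_{U_\Lambda}W$. If $M\ge1/\eta$ and $\sup_{U_1}W>(1-\eta)M$, then $W\ge c_0M$ on $U_{1/4}$.*

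*Proof.* There are $x_1\in U_1$ and a unit vector $e$ with $\xi(x_1)\cdot e\ge(1-2\eta)M$. Put $w=\xi\cdot e$ and $\omega_e=e_k\omega_k$.

*Step 1: $\nu\cdot e\geq\frac34$ on most of $U_1$.* Let $h(s)=(2s/M-1)_+^2$. On $U_\Lambda$ we have $h(w)\le1$, $h'(w)\le4/M$ and $0\le h''(w)\le8/M^2$. Where $h'(w)\ne0$ we have $M/2\le W\le M$.

Test (2.3), in the direction $e$, with $M^2h'(w)\zeta$, where $\zeta\ge0$. Use $a(\nabla w+\omega_e,\nabla w)\ge-C$ and put $\vartheta=\min(M/W,2)^2$. This gives
$$\int\vartheta\,\delta(h(w))\cdot\delta\zeta\,d\mu\le C\int\big(M^{-1}|\delta\zeta|+(M^{-2}+|\nabla H|)\zeta\big)d\mu.$$
So Proposition 7 applies to $1-h(w)$ with $k=C\eta$. This function is at most $8\eta$ at $x_1$, and it exceeds $\frac34$ wherever $\nu\cdot e<\frac34$. Hence
$$\mu(U_1\cap\{\nu\cdot e<\tfrac34\})\le C\eta.\tag{6.1}$$

*Step 2: $\xi$ stays near a cone.* Let $g=\nu\cdot e+1/W$. For $\kappa\in[\frac12,\frac34]$ put
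$$\Phi=W(\kappa-g)=\kappa W-w-1,\qquad\Phi_k=\kappa\nu_k-e_k,\qquad f=(\kappa-g)_+.$$
Then $\nabla\Phi=\Phi_k\nabla\xi_k$ and $f\le2$. Also $W\ge\frac12$ on $\{\Phi>0\}$. Test (2.3) with $\zeta^2\Phi_+\Phi_k$ and sum over $k$:
$$\int_{\{\Phi>0\}}\Big[\frac{a(\nabla\Phi+\Phi_k\omega_k,\ \zeta^2\nabla\Phi+2\zeta\Phi\nabla\zeta)}{W^2}+\kappa\zeta^2f\,\partial_k\nu_i\,\partial_i\nu_k\Big]d\mu=-\int\zeta^2f\,\Phi_k\partial_kH\,d\mu.$$
Let $\Sigma=W^{-1}a^{1/2}(\partial_k\xi_j)_{kj}\,a^{1/2}$. Then $|\delta\nu|=|\Sigma a^{1/2}|\le|\Sigma|$ and $|\Sigma-\Sigma^T|\le C/W$. Therefore
$$\partial_k\nu_i\,\partial_i\nu_k=\operatorname{tr}\Sigma^2=|\Sigma|^2-\tfrac12|\Sigma-\Sigma^T|^2\ge|\delta\nu|^2-CW^{-2}.$$
Young's inequality now gives
$$\int_{\{g<\kappa\}}\zeta^2\big(W^{-2}|\delta\Phi|^2+f|\delta\nu|^2\big)d\mu\le C\int_{\{g<\kappa\}}(\zeta^2+|\delta\zeta|^2)\,d\mu.$$

We have $\delta\Phi/W=(\kappa-\nu\cdot e)\delta v-\delta(\nu\cdot e)$, and $\kappa-\nu\cdot e>1/W$ on $\{g<\kappa\}$. On that set it follows that
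$$|\delta g|\le|\delta\nu|+|\delta v|/W\le2|\delta\nu|+|\delta\Phi|/W.$$
Thus $|\delta f^{3/2}|^2\le C(W^{-2}|\delta\Phi|^2+f|\delta\nu|^2)$ there, and (3.5) gives
$$\|\zeta f^{3/2}\|^2_{L^{2q}(\mu)}\le C\int_{\{g<\kappa\}}(\zeta^2+|\delta\zeta|^2)\,d\mu\qquad(\zeta\in\mathrm{Lip}_c(U_1)).$$

Take $\kappa_i=\frac12+2^{-i-2}$, $s_i=\frac12+2^{-i-1}$ and $y_i=\mu(U_{s_i}\cap\{g<\kappa_i\})$. Then $y_{i+1}\le C^{i+1}y_i^q$, and $y_0\le C\eta$ by (6.1). For small $\eta$ we get $y_i\to0$, so $g\ge\frac12$ on $U_{1/2}$. Hence $\bar w=w+2$ satisfies
$$1+W/2\le\bar w\le2+W\quad\text{on }U_{1/2}.\tag{6.2}$$

*Step 3: a weighted Sobolev inequality.* Points where $W$ is very small have not yet been excluded, so we absorb them into the measure. Put $\varpi=1+W^{-2}$ and $\tilde\mu=\varpi\mu$.

For $f\in\mathrm{Lip}_c(U_2)$ let $N^2=\int(f^2+|\delta f|^2)\,d\tilde\mu$. By Lemma 3, $\varpi^{1+p_0/2}\le C(1+A^2W^{-p_0})$. Also $W^{-p_0}\le\varpi$. So (2.5) gives
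$$\int f^2\varpi^{1/\tau}d\mu\le CN^2,\qquad\tau=(1+p_0/2)^{-1}.\tag{6.3}$$
Let $\tilde q=\tau+q(1-\tau)>1$. By Hölder's inequality and (3.5),
$$\int|f|^{2\tilde q}d\tilde\mu\le\Big(\int f^2\varpi^{1/\tau}d\mu\Big)^\tau\Big(\int|f|^{2q}d\mu\Big)^{1-\tau}\le CN^{2\tilde q}.$$
So (M) holds for $\tilde\mu$. Moreover $\tilde\mu(U_2)\le C$ by (2.5) with $p=0$, and then (6.3) gives $\int_{U_1}\varpi^{1/\tau}d\mu\le C$.

*Step 4: the lower bound.* Test (2.3), in the direction $e$, with $\zeta^2\bar w^{1-p}$, where $p\ge2$ and $\zeta\in\mathrm{Lip}_c(U_{1/2})$. Since $\bar w\ge1$ and $W\le2\bar w$,
$$\int\zeta^2\bar w^{-p}|\delta\bar w|^2\frac{dx}W\le C\int(\zeta^2+|\delta\zeta|^2)\bar w^{2-p}\frac{dx}W.$$
By (6.2), $\bar w^2dx/W$ is comparable to $d\tilde\mu$. So (M) applies to $1/\bar w$ and $\tilde\mu$. With $p=p_0(1-\tau)$, Hölder's inequality gives
$$\sup_{U_{1/4}}\bar w^{-p}\le C\int_{U_{1/2}}W^{-p}\varpi\,d\mu\le C\Big(\int_{U_1}W^{-p_0}d\mu\Big)^{1-\tau}.$$
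By Lemma 3, Proposition 7 applies to $W^{-p_0}$ with $k=0$. It bounds the last integral by $C\inf_{U_1}W^{-p_0}\le CM^{-p_0}$. Hence $W\ge\bar w-2\ge cM-2$ on $U_{1/4}$. This is at least $cM/2$ if $\eta$ is small. ∎

**Proposition 10.** *Let $u$ be a smooth solution of (2.1) on $B_{r_1}(x_0)$, with $\varepsilon\le1$. Assume that $|\nabla F|,|\nabla^2F|\le K$, $|\omega\wedge\sigma|\ge|\sigma|/K$, and $W,|H|,|\nabla H|\le L$. Then*
$$|\xi(x)-\xi(x_0)|\le C(|x-x_0|+\varepsilon^2)^\alpha,$$
*where $\alpha=\alpha(m,K)>0$ and $C=C(m,K,L,r_1)$.*

*Proof.* By (2.2) with $r=1$ we may assume $x_0=0$, $u(0)=0$ and $F(0)=0$. Rescaling by $r$ maps $U_{rs}$ to $U_s$. For a small $r_0=r_0(m,K,L,r_1)$ and $\varepsilon/\eta\le r\le r_0$, the rescaled solution is $\eta$-flat on $B_{2\Lambda}$. If there are no such $r$, the conclusion is trivial. Below, $r$ always lies in this range.

Let $M(r)=\sup_{U_r}W$. By Lemma 9, for each $r$ one of the following holds:

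1. $M(r)\le(1-\eta)M(\Lambda r)+r/\eta$;
2. $W\ge c_0M(\Lambda r)$ on $U_{r/4}$.

Run through the radii $r_0\Lambda^{-i}$, and let $r_*$ be the first at which the second alternative holds, if there is one. Iterating the first alternative gives $M(r)\le Cr^{2\alpha}$ down to $r_*$, or through the whole range if there is no $r_*$. Here $\alpha=\alpha(m,K)\in(0,\frac12)$.

For $r\le r_*/\Lambda^2$, rescale by $r$ and put $M_*=M(\Lambda r_*)/r$. Then $\vartheta=(M_*/W)^2$ lies in $[1,c_0^{-2}]$ on $U_\Lambda$. Also $M_*|\nabla H_r|\le L^2r\le1$ if $r_0$ is small. By (2.3),
$$\Big|\int\vartheta\,\delta\xi_k\cdot\delta\zeta\,d\mu\Big|\le C(m,K)\int(|\delta\zeta|+|\zeta|)\,d\mu.$$
Apply Proposition 7 to $\sup_{U_\Lambda}\xi_k-\xi_k$ and to $\xi_k-\inf_{U_\Lambda}\xi_k$, add the results, and use (3.6). Scaling back gives
$$\operatorname{osc}_{U_r}\xi_k\le(1-c)\operatorname{osc}_{U_{\Lambda r}}\xi_k+Cr,\qquad c=c(m,K).$$

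After decreasing $\alpha$, we obtain $\operatorname{osc}_{U_r}\xi\le Cr^{2\alpha}$ in the whole range. Finally, $|\nabla u|\le L+K$ on $B_{r_0}$, so $U_r\supset B_{r^2/(L+K)}$. The estimate follows. ∎

## 7. Proof of Theorem 1

**Lemma 11.** *Let $F,H,\varphi$ be smooth on $\overline B_R$, with $R\sup|H|<m-1$, and let $\varepsilon>0$. Then (2.1) has a smooth solution with $u=\varphi$ on $\partial B_R$.*

*Proof.* By [GT, Theorems 11.8 and 13.2], used as in [CHY, §4], it suffices to bound in $C^1$ the solutions with data $(sF,sH,s\varphi)$, $0\le s\le1$. The following estimates are uniform in $s$, and may depend on $\varepsilon$.

For $x\neq0$, the operator in (2.1) applied to $\varphi\pm N(R-|x|)$ equals $\mp(m-1+O(1/N))/|x|$. A smooth function cannot touch the upper cone from below, or the lower cone from above, at the vertex. So for large $N$ these functions are barriers. They bound $|u|$ in $B_R$ and $|\nabla u|$ on $\partial B_R$.

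We have $Wa\nabla u=\varepsilon^2\nu-WaF$ and $\partial_j(Wa_{jk})=\omega_{kj}\nu_j-H\xi_k$. Hence $|\mathcal Lu|\le C$ where $W\ge1$. Where $W$ is large, we also have $|\delta u|\ge\varepsilon/2$ by (2.7), and $\mathcal Lv\ge\frac12|\delta v|^2-C$ by (2.4).

At an interior maximum of $v+Nu$ with $W$ large, $\delta v=-N\delta u$, and so $0\ge N^2\varepsilon^2/8-C-CN$. This is impossible for large $N$. Therefore $W$ is bounded. ∎

Let $u$ be a local minimizer. Take a ball $B\Subset\Omega$ of radius $R$ with $R\max_{\overline B}|H|<m-1$ and $|Du|(\partial B)=0$. Let $\varphi_j,F_j,H_j$ be mollifications of $u,F,H$, and put $\xi^j=\nabla\varphi_j+F_j$. Then $\int_B|\xi^j|\to|Du+F|(B)$. Also $\varphi_j\to u$ strictly in $BV(B)$, and hence in $L^1(\partial B)$.

Let $u_j$ be given by Lemma 11 for these data and $\varepsilon=1/j$, with associated quantities $\xi_j,W_j,\nu_j$. Testing its equation with $\varphi_j-u_j$ gives
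$$0\le I_j:=\int_B(|\xi^j|-\nu_j\cdot\xi^j)=\int_B(|\xi^j|+H_j\varphi_j)-\int_B(\nu_j\cdot\xi_j+H_ju_j).\tag{7.1}$$
We have $\nu_j\cdot\xi_j\ge W_j-1/j$ and $\|u_j-\varphi_j\|_1\le\frac Rm\|\nabla(u_j-\varphi_j)\|_1$. So (7.1) bounds $\int_BW_j$ and $\|u_j\|_1$.

Proposition 8, applied after the rescaling (2.2), bounds $W_j$ locally uniformly in $B$. By Proposition 10, a subsequence of $u_j$ converges in $C^1_{loc}(B)$ to some $u_*\in C^{1,\alpha}_{loc}(B)$.

It remains to identify $u_*$ with $u$. Compare $u$ with the function equal to $u_j$ in $B$ and to $u$ outside. This gives
$$\mathcal F(u;B)\le\mathcal F(u_j;B)+\int_{\partial B}|\varphi_j-u|,$$
so $I_j\to0$ by (7.1). Since
$$|\nu_j\wedge\xi^j|^2\le2|\xi^j|\,(|\xi^j|-\nu_j\cdot\xi^j),$$
we get $\nu_j\wedge\xi^j\to0$ in $L^1(B)$. The local bound on $W_j$ then gives $\xi_j\wedge\xi^j\to0$ in $L^1_{loc}(B)$. But
$$d(\xi_j\wedge\xi^j)=dF_j\wedge d(\varphi_j-u_j),$$
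and $dF_j\to\omega$ uniformly. In the limit, $\omega\wedge D(u-u_*)=0$ as a measure. By (R), $u-u_*$ is constant. Thus $u\in C^{1,\alpha}_{loc}(B)$, and $\xi_j\to\nabla u+F$ locally uniformly.

By $W^{-1}\le CA$ and (2.5), the integrals $\int W_j^{-1}dx$ are locally bounded. Fatou's lemma gives $|\nabla u+F|^{-1}\in L^1_{loc}$, so the singular set is null.

In the Heisenberg case $F_j=F$, the ball $B$ may have any radius, and (2.2) preserves $K$ for all $r>0$. So $\alpha=\alpha(n)$, and Proposition 8 at scale $r/5$ gives (1.1).

Finally, near a nonsingular point some component $X_i(u_j-t)$ of $\xi_j$ is bounded away from zero, uniformly for large $j$. By the implicit function theorem, the graphs of $u_j$ are there intrinsic $X_i$-graphs over a fixed domain, with uniformly bounded Euclidean $C^1$ norms. They are minimal for the approximating Riemannian metrics. By [CCM, Theorem 1.2], for $n\ge2$ a limit of such graphs is smooth. Hence $u$ is smooth near that point. ∎

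## 8. Proof of Theorem 2

**(a)** By (1.2), $J$ is coercive on $BV(\Omega)$. It is lower semicontinuous in $L^1$, as one sees by extending competitors by a fixed $W^{1,1}$ function with trace $\varphi$. So a minimizer exists.

Two minimizers $u,u'$ are $C^1$ by Theorem 1. Put $\xi=\nabla u+F$ and $\xi'=\nabla u'+F$. The average of $u$ and $u'$ is also a minimizer, so $|\xi+\xi'|=|\xi|+|\xi'|$, and hence $\xi\wedge\xi'=0$. The forms are continuous and $d\xi=d\xi'=\omega$. Mollification therefore justifies
$$0=d(\xi\wedge\xi')=\omega\wedge d(u'-u).$$
By (R), $u'-u$ is constant. The same argument gives uniqueness for the $W^{1,1}$ minimizers of [CHY] with given boundary values.

**(b)** For $k\ge\sup\varphi$, compare $u$ with $\min(u,k)$. By (1.2), $w=(u-k)_+$ satisfies
$$\kappa_0\Big(\int_\Omega|\nabla w|+\int_{\partial\Omega}w\Big)\le2\sup|F|\,|\{u>k\}|.$$
Sobolev's inequality gives $\int(u-k)_+\le C|\{u>k\}|^{1+1/m}$, so $u$ is bounded above. By symmetry it is bounded.

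We adapt the Jenkins–Serrin barriers (see [GT, Chapter 14]). Let $d$ be the distance to $\partial\Omega$ and $\mathbf n=\nabla d$. For a smooth $\tilde\varphi$ put $G=\nabla\tilde\varphi+F$. Let $G_T$ be the part of $G$ orthogonal to $\mathbf n$, and let $\operatorname{div}_TG=(I-\mathbf n\otimes\mathbf n):\nabla G$.

For $\psi=\tilde\varphi+g(d)$ put $\xi=g'\mathbf n+G$ and $N=\xi/|\xi|$. When $|g'|$ is large,
$$|\xi|\operatorname{div}N=g''\frac{|G_T|^2}{|\xi|^2}+g'\Delta d+\operatorname{div}_TG+O(1/|g'|).\tag{8.1}$$
The term in $g''$ is useless where $G_T=0$. We use (R) to choose $\tilde\varphi$ so that $\operatorname{div}_TG$ is very negative there.

Fix $x_0\in\partial\Omega$ and $\eta>0$. Choose coordinates $(y,x_m)$ centred at $x_0$ in which $\partial\Omega$ is locally a graph tangent to $\{x_m=0\}$. Let $f(y)$ be the pullback of $F$ to this graph. It is a $C^1$ form.

There is a quadratic polynomial $p$ with $p(0)=0$ and $\nabla p+f=Sy+o(|y|)$, where $S$ is antisymmetric. By (R), $S\ne0$. Let $z$ be the projection of $y$ onto $(\ker S)^\perp$. For $b_1,b_2\ge1$ set
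$$\tilde\varphi=\varphi(x_0)+\eta+p(y)+b_1|y|^2+\eta e^{-b_2|z|^2}.$$
On $\partial\Omega$, $G_T=0$ if and only if $\nabla_y\tilde\varphi+f=0$. The vectors $Sz$, $z$ and $y-z$ are mutually orthogonal, so
$$|\nabla_y\tilde\varphi+f|\ge(|Sz|^2+4|y-z|^2)^{1/2}-o(|y|),$$
with an error independent of $b_1,b_2$. Hence, on a fixed patch $\Pi=\{|y|\le r\}$ of $\partial\Omega$, $G_T$ vanishes only at $x_0$.

Choose $b_1$ so large that $\tilde\varphi\ge\varphi$ on $\Pi$ and $\tilde\varphi>\sup u$ for $|y|=r$, whatever $b_2$ is. Then choose $b_2$ so large that $\operatorname{div}_TG+|H||G\cdot\mathbf n|<0$ at $x_0$.

The curvature hypothesis gives $\Delta d+|H|\le C_0d$ near $\partial\Omega$. By compactness, for large $\lambda$,
$$-\tfrac\lambda2|G_T|^2+C_0/\lambda+\operatorname{div}_TG+|H||G\cdot\mathbf n|\le-c<0\quad\text{near }\Pi.\tag{8.2}$$

Take $g(d)=\lambda^{-1}\log(1+kd)$ on the layer $D=\{|y|<r,\ 0<d<k^{-1/2}\}$ of $\Omega$ along $\Pi$. Then $g''=-\lambda g'^2$, $dg'\le1/\lambda$ and $|\xi|=g'+G\cdot\mathbf n+O(1/g')$. Both $\inf_Dg'$ and $g(k^{-1/2})$ tend to infinity with $k$. So for large $k$, (8.1) and (8.2) give $\operatorname{div}N<H$ in $D$, and $\psi>\sup u$ on $\Omega\cap\partial D$.

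Let $w=(u-\psi)_+$ in $D$ and $w=0$ elsewhere. By convexity of the norm,
$$0\ge J(u)-J(u-w)\ge\int_D(N\cdot\nabla w+Hw)+\int_{\partial\Omega}w\ge\int_D(H-\operatorname{div}N)w.$$
So $w=0$, and $\limsup_{x\to x_0}u\le\varphi(x_0)+2\eta$. Changing the signs of $u,F,H,\varphi$ gives the matching lower bound. Thus every minimizer attains $\varphi$ continuously, and (a) gives uniqueness.

**(c)** Suppose $H_{\partial\Omega}(x_0)<0$. Choose $r$ so that $d_2=\operatorname{dist}(\cdot,\partial\Omega)$ is $C^2$ with $\Delta d_2\ge c>0$ on the closure of $D_2=\Omega\cap B_r(x_0)$. On $D_1=\Omega\setminus\overline B_r(x_0)$ put $d_1=|x-x_0|-r$. Then $\Delta d_1$ also has a positive lower bound.

Let $\ell=\operatorname{diam}\Omega$ and $\psi_i=b\,(i\sqrt\ell-\sqrt{d_i})$ for $i=1,2$. Formula (8.1) applies to both distance functions, with $G=F$. It gives $\operatorname{div}N_i=-\Delta d_i+O(1/b)<0$ in $D_i$ for a large fixed $b$. On $\{d_i=0\}$, the field $N_i$ extends continuously as the outer unit normal of $D_i$.

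Let $\varphi$ vanish outside $B_r(x_0)$, and suppose a minimizer $u\in C(\overline\Omega)$ attains it. Suppose that $u\le\psi_i$ on $\partial D_i\setminus\{d_i=0\}$. Then $w=(u-\psi_i)_+\chi_{D_i}$ satisfies
$$0\ge J(u)-J(u-w)\ge\int_{D_i}N_i\cdot\nabla w-\int_{\partial D_i\cap\{d_i=0\}}w=-\int_{D_i}w\operatorname{div}N_i,$$
so $u\le\psi_i$ in $D_i$.

The boundary hypothesis holds for $i=1$. The conclusion $u\le b\sqrt\ell$ in $D_1$ then supplies it for $i=2$. Hence $\varphi(x_0)\le2b\sqrt\ell$. Since $b$ does not depend on $\varphi$, this fails for a suitable smooth $\varphi$. ∎
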